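# Global convergence towards pulled fronts and global behaviour of solutions for gradient systems on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** The invasion of an unstable homogeneous equilibrium is studied for systems $u_t=-\nabla V(u)+u_{xx}$ on the real line, with $u$ vector-valued. Initial conditions approach the equilibrium faster than any exponential ahead of the invasion, and are otherwise arbitrary. Under one generic hypothesis on $V$, every solution invading at the linear spreading speed is shown to approach pulled travelling fronts. This extends to gradient systems the theorems of Kolmogorov–Petrovskii–Piskunov and Bramson, and requires neither a comparison principle nor spectral information on the fronts. As a consequence, for a generic potential, arbitrary equilibria at the two ends of space, and an open dense set of such initial conditions, the solution approaches, uniformly in space, a finite superposition of travelling fronts and standing profiles. The proof relies on an almost monotone frequency function and on a renormalized energy.

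## 1. Introduction

Consider the parabolic system
$$u_t=-\nabla V(u)+u_{xx},\qquad x\in\mathbb R,\quad t\ge0,\quad u(x,t)\in\mathbb R^d. \tag{1.1}$$
If $e$ is a critical point of the potential $V$ and $c$ is a positive speed, the weighted energy
$$\mathcal E_c(t)=\int_{\mathbb R}e^{c(x-ct)}\Big(\tfrac12|u_x|^2+V(u)-V(e)\Big)dx$$
satisfies, when it is finite,
$$\mathcal E_c'(t)=-\int_{\mathbb R}e^{c(x-ct)}|u_t+cu_x|^2\,dx .$$
These Lyapunov functions go back to Fife and McLeod [FM] and were developed, among others, by Muratov [M] and Risler [R1]. For $d\ge2$, where solutions cannot in general be compared, they are the main global tool.

Risler [R2] used them to describe all solutions that are close to *stable* equilibria at both ends of space. For a generic potential, such a solution splits into stacked travelling fronts and slowly separating standing profiles. Oliver-Bonafoux and Risler [OR1] then considered an *unstable* equilibrium. They proved convergence towards *pushed* fronts when $\mathcal E_c$ becomes negative for some $c$ above the linear spreading speed. They also obtained an existence theorem for pulled or pushed fronts [OR2].

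This leaves out convergence towards *pulled* fronts, which travel at the linear spreading speed. That is the situation of the oldest example, the Fisher–KPP equation, where convergence [KPP] and the logarithmic delay of the front [B] were obtained by comparison and probabilistic arguments; see also [HNRR, NRR]. Without such tools, the earlier results known to us are local. They comprise the stability of critical fronts [BK, EW, G], and the selection theorems of Avery and Scheel [AS] and Avery [A]. The latter assume that a marginally stable front exists, and treat open sets of steep initial conditions close to it. That steep initial conditions select such fronts is the content of the marginal stability conjecture [vS].

The present paper proves global convergence towards pulled fronts for system (1.1) (Theorem 1). It then extends the description of [R2] to arbitrary equilibria at the ends of space (Theorem 2).

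The difficulty is that, in the frame travelling at the linear speed, the energy is carried by the leading edge of the solution. The interface falls behind, so that its weight tends to zero and integrability of the dissipation says nothing about it. Moreover the leading edge has no sign. It could a priori decay faster than any power of time, and overturn the interface again and again. Three arguments deal with this.

1. A compactness lemma shows that the interface acts on the leading edge as an absorbing boundary, up to an error controlled by the dissipation.
2. A frequency function, built from the nonlinear energy with a Gaussian weight, excludes decay rates between polynomial and exponential.
3. Once the leading edge has been identified and subtracted, a renormalized energy is almost decreasing in the frame of the interface.

Several ideas are borrowed. The picture of the leading edge as a solution of the Dirichlet heat equation is that of [EvS, HNRR]. Parabolic frequency functions and Gaussian weights come from unique continuation [P, EKPV], and expansions by moments are classical [DZ]. The Laplace transform of Section 6.2 is akin to the exact relation of [BBD] for the Fisher–KPP equation.

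## 2. Assumptions, notation, and statement of the results

### 2.1 Coercivity, steep initial conditions, invasion speed

The potential $V$ is of class $C^3$ and satisfies
$$\liminf_{|u|\to\infty}\frac{u\cdot\nabla V(u)}{|u|^2}>0. \tag{H$_{\rm coerc}$}$$
Every bounded continuous $u_0$ then generates a global solution, bounded in terms of $V$ and $\sup|u_0|$ (see [R3]).

Let $\mathcal M$ be the set of nondegenerate local minimum points of $V$. A critical point $e$ is *unstable* if the least eigenvalue $-\mu$ of $D^2V(e)$ is negative. In this case $\mathcal N_e$ denotes the corresponding eigenspace, and $c_{\rm lin}=2\sqrt\mu$ is the *linear speed* of $e$.

**Definition (steep initial condition, invasion speed).** A bounded continuous function $u_0$ is *steep towards $e$ at $+\infty$* if $\sup_x(1+e^{\lambda x})|u_0(x)-e|$ is finite for every $\lambda>0$. These norms define the topology on the set of such functions. The *invasion speed* of the corresponding solution is
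$$c_{\rm inv}=\inf\Big\{c>0:\ \sup_{x\ge ct}|u(x,t)-e|\to0\text{ as }t\to\infty\Big\}.$$
The same notions at $-\infty$ are defined by reflection.

### 2.2 Travelling fronts and asymptotic patterns

A *front invading $e$ at the speed $c>0$* is a nonconstant bounded solution of
$$\phi''+c\phi'=\nabla V(\phi) \tag{2.1}$$
that tends to $e$ at $+\infty$. When $e$ is unstable, the front is called:

- *pushed* if $c>c_{\rm lin}$ and $e^{c\xi/2}(\phi(\xi)-e)\to0$ at $+\infty$;
- *critical* if $c=c_{\rm lin}$ and $e^{c\xi/2}(\phi(\xi)-e)=O(1)$ at $+\infty$;
- *pulled, with amplitude $a\in\mathcal N_e\setminus\{0\}$*, if $c=c_{\rm lin}$ and $e^{c\xi/2}(\phi(\xi)-e)=a\xi+O(1)$ at $+\infty$.

Let $\Phi(a)$ be the set of pulled fronts with amplitude $a$. It contains at most one translate of each front.

A *bistable asymptotic pattern connecting $m_-$ to $m_+$*, in the sense of [R2], is a function
$$\mathcal P(x,t)=m_-+\sum_{i=1}^q\big[\phi_i(x-x_i(t))-\phi_i(-\infty)\big],\qquad q\ge0 .$$
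Here the $\phi_i$ are nonconstant solutions of (2.1), with real speeds $c_i$, that form a chain of connections between points of $\mathcal M$, from $m_-$ to $m_+$. The positions satisfy $x_i'\to c_i$ and $x_{i+1}-x_i\to+\infty$.

### 2.3 Generic hypotheses on the potential

Theorem 1 requires one hypothesis on the unstable point $e$.

**(H$_{\rm crit}$)** No critical front invades $e$.

This excludes the borderline between pushed and pulled invasion. It holds automatically if $V(u)-V(e)\ge-\frac\mu2|u-e|^2$ for all $u$ (Section 7.1). Theorem 2 requires two more hypotheses.

**(H$_{\rm wake}$)** Every pushed or pulled front invading $e$ tends to a point of $\mathcal M$ at $-\infty$.

**(H$_{\rm count}$)** Up to translation, there are at most countably many such fronts.

Let **(G\*)** be the condition that $V$ is a Morse function and that these three hypotheses hold at every unstable point. Let **(G)** be the set of generic hypotheses of [R2], namely:

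- the fronts invading a point of $\mathcal M$ tend to a point of $\mathcal M$ at $-\infty$;
- their speeds form a set with empty interior;
- for each speed, including zero, the normalized profiles form a totally disconnected set;
- $V$ has finitely many critical values;
- every critical point at the same level as a point of $\mathcal M$ belongs to $\mathcal M$.

### 2.4 Main results

**Theorem 1 (invasion implies convergence).** *Assume* (H$_{\rm coerc}$), *and let $e$ be an unstable critical point satisfying* (H$_{\rm crit}$). *Let $u_0$ be steep towards $e$ at $+\infty$.*

1. *If $c_{\rm inv}>c_{\rm lin}$, the solution approaches pushed fronts, in the sense of Theorem A below.*
2. *If $c_{\rm inv}=c_{\rm lin}$, there exist an integer $k\ge0$ and a vector $a\in\mathcal N_e\setminus\{0\}$ such that, with*
$$X(t)=c_{\rm lin}t-\frac{2k+3}{c_{\rm lin}}\ln t ,$$
*the set $\Phi(a)$ is nonempty and, for every $L>0$,*
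$$\inf_{\phi\in\Phi(a)}\ \sup_{y\ge-L}|u(X(t)+y,t)-\phi(y)|\to0\quad\text{as }t\to\infty .$$

*Under* (H$_{\rm count}$), *the convergence is in both cases towards a single front.*

The convergence in item 1 comes from [OR1]. The new part is item 2. It makes no assumption on the size or sign of $u_0$, on the other eigenvalues of $D^2V(e)$, or on the existence or stability of a front.

**Theorem 2 (global asymptotic behaviour).** *Assume* (H$_{\rm coerc}$), (G) *and* (G\*). *Let $e_-$ and $e_+$ be any two critical points, and let $u_0$ be steep towards $e_\pm$ at $\pm\infty$. At each end where $e_\pm$ is unstable, assume that the invasion speed is not less than the linear speed. Then there are points $m_\pm\in\mathcal M$ and a bistable asymptotic pattern $\mathcal P$ connecting $m_-$ to $m_+$ such that*
$$\sup_{x\in\mathbb R}\Big|u(x,t)-\mathcal P(x,t)-\big[\phi_+(x-X_+(t))-m_+\big]-\big[\phi_-(-x-X_-(t))-m_-\big]\Big|\to0 .$$
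*If $e_\pm\in\mathcal M$, then $m_\pm=e_\pm$ and the corresponding bracket is absent. Otherwise $\phi_\pm$ is a pushed or pulled front connecting $m_\pm$ to $e_\pm$, and $X_\pm'$ tends to its speed.*

### 2.5 Additional results

As in [JR], potentials are topologized by perturbations that are bounded together with their derivatives up to order three.

**Proposition 1 (genericity).** *The coercive potentials satisfying* (G) *and* (G\*) *form a residual subset of the coercive potentials.*

For (G) this is due to Joly and Risler [JR]. A transversality theorem for pushed and pulled fronts, by Joly, Oliver-Bonafoux and Risler, is quoted in [OR1]. No priority is therefore claimed for Proposition 1; a proof by the method of [JR] is included for completeness.

**Proposition 2 (slow invasion is exceptional).** *Under the hypotheses of Theorem 1, the initial conditions with $c_{\rm inv}<c_{\rm lin}$ form a nowhere dense set. Moreover $c_{\rm inv}\ge c_{\rm lin}$ holds in a neighbourhood of every $u_0$ such that, for some $x_1<x_0$ and some $p\in\mathcal N_e$,*
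$$u_0=e\ \text{ on }[x_0,\infty),\qquad p\cdot(u_0-e)\ge|u_0-e|>0\ \text{ on }(x_1,x_0). \tag{2.2}$$

Condition (2.2) involves only one end of space, so it can be arranged at both ends at once. Hence, *for a generic potential and any two critical points $e_\pm$, the conclusion of Theorem 2 holds for an open dense set of steep initial conditions.*

### 2.6 Additional questions

Solutions with $c_{\rm inv}<c_{\rm lin}$ can occur, for instance inside an invariant subspace, and they are not described here. Neither is the case where (H$_{\rm crit}$) fails. We also do not prove that Bramson's value $k=0$ is the one taken by most initial conditions.

### 2.7 Organization of the paper

Section 3 contains the interface inequality. Sections 4 and 5 are the core of the proof of Theorem 1. Section 6 completes the proofs of the theorems and proves Proposition 2. Section 7, which is independent of Sections 4–6, deals with the profiles of fronts.

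## 3. Preliminaries

### 3.1 Two results from earlier work

**Theorem A** ([OR1], main theorem). *Let $u_0$ be steep towards $e$ at $+\infty$. Assume that $\mathcal E_c(t_0)<0$ for some $c>c_{\rm lin}$ and some $t_0>0$. Then there are a speed $c_*>c_{\rm lin}$ and a $C^1$ function $X$, with $X'\to c_*$, such that $u(X(t)+\cdot,t)$ approaches the set of normalized pushed fronts of speed $c_*$, uniformly on each $[-L,\infty)$. In particular $c_{\rm inv}=c_*$.*

Fronts are normalized here by placing at the origin their last point at some fixed small distance from $e$.

**Theorem B** ([R2], Sections 4–6). *Assume* (H$_{\rm coerc}$) *and* (G). *Let $m_\pm\in\mathcal M$, and let $x_\pm(t)$ be $C^1$ functions such that $\pm x_\pm'$ have positive limits and $u(x_\pm(t)+\cdot,t)\to m_\pm$ locally uniformly. Then there is a bistable asymptotic pattern $\mathcal P$ connecting $m_-$ to $m_+$ such that $\sup_{[x_-(t),x_+(t)]}|u-\mathcal P|\to0$. Its items lie between $x_-$ and $x_+$, at distances from them that tend to infinity.*

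The assumption of Theorem B is hypothesis (H$_{\rm hom}$) of [R2]. Section 6 of that paper first checks it for bistable solutions and then derives the conclusion from it.

### 3.2 Normalization and notation

Until the end of Section 6.2, the hypotheses of Theorem 1 are in force. After a translation and a parabolic rescaling,
$$e=0,\qquad V(0)=0,\qquad \mu=1,\qquad c_{\rm lin}=2 .$$
Let $B=D^2V(0)+\mathrm{Id}\ge0$, and let $P$ be the orthogonal projector onto $\ker B$. Let $\beta$ be the least positive eigenvalue of $B$, with $\beta=1$ if there is none. Fix $\kappa\in(0,\frac1{10})$ with $\kappa^2<\beta$, and let $\theta=1-\kappa$.

Let $K\ge\sup|u|$, and write
$$R(v)=V(v)-\tfrac12D^2V(0)v\cdot v,\qquad N=\nabla R .$$
For $|v|\le K$ we have $|R(v)|\lesssim|v|^3$ and $|N(v)|\lesssim|v|^2$.

The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mathbb R)$. A prime denotes the space derivative, except on functions of time alone.

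Since $|\nabla V(u)|\lesssim|u|$ along the solution, Duhamel's formula gives, for $\lambda\ge0$,
$$\sup_xe^{\lambda x}|u(x,t+t')|\le e^{(\lambda^2+C)t'}\sup_xe^{\lambda x}|u(x,t)|. \tag{3.1}$$
Thus $u(\cdot,t)$ remains steep. By parabolic regularity, so are $u_x,u_{xx},u_t,u_{xt}$ for $t>0$, and these derivatives are bounded for $t\ge1$. This justifies the differentiations and integrations by parts below. The trivial case where $u(\cdot,t)\equiv0$ at some time is set aside.

Let
$$v(\xi,t)=u(\xi+2t,t),\qquad w=e^\xi v,\qquad g=e^\xi N(v).$$
Then
$$w_t=w''-Bw-g, \tag{3.2}$$
and $E=\mathcal E_2$ satisfies
$$E=\int\Big(\tfrac12|w'|^2+\tfrac12Bw\cdot w+e^{2\xi}R(v)\Big)d\xi,\qquad E'=-\|w_t\|^2 .$$

### 3.3 The interface inequality

In this subsection $v$ is any nonzero $C^2$ function with $|v|\le K$ and $e^{\theta\xi}v\to0$ at $+\infty$. Its *interface position* $b$ is defined by
$$e^{\theta b}=\max_\xi e^{\theta\xi}|v(\xi)|,\qquad\text{so that}\qquad |v|\le\min\big(K,e^{-\theta(\xi-b)}\big).$$
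Given a $C^2$ function $f$ with $|f'|\le\frac1{10}$, let
$$\psi=e^{\xi+f}v,\qquad G=e^{\xi+f}N(v),\qquad s=e^{2\xi+2f}\big(v\cdot N(v)-2R(v)\big),\qquad I=e^{2b+2f(b)} .$$
Since $\theta>\frac9{10}$,
$$|G|\lesssim\sqrt I\,e^{-|\xi-b|/2},\qquad |s|+e^{2\xi+2f}|R(v)|\lesssim I\,e^{-|\xi-b|/2}. \tag{3.3}$$
Direct differentiation gives
$$G\cdot\psi'=\big(e^{2\xi+2f}R(v)\big)'+(1+f')s. \tag{3.4}$$

**Lemma 3.1 (interface inequality).** *There are positive constants $\eta_0,c_0,C_0$, independent of $v$, with the following property. Suppose $|f'|\le\eta_0$, let $q$ be a function with $|q|\le\eta_0$, and let $Z=-\psi''+B\psi+G+q\psi$. Then both $\int s$ and $\int G\cdot\psi'$ are at least $c_0I-C_0\|Z\|^2$.*

*Proof.* By (3.3) and (3.4), the two integrals differ by $O(\eta_0I)$. It suffices to treat the first.

Suppose the claim fails. Then there are $v_n,f_n,q_n$ with $|f_n'|,|q_n|\le1/n$ and $\int s_n<I_n/n-n\|Z_n\|^2$. Translating, or adding a constant to $f_n$, multiplies all three terms by the same factor. So we may assume $b_n=0$ and $f_n(0)=0$, whence $I_n=1$. By (3.3),
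$$\|Z_n\|\to0,\qquad\limsup\int s_n\le0 .$$
Let $\xi_n$ satisfy $|v_n(\xi_n)|=e^{-\theta\xi_n}$. This sequence is bounded below, because $|v_n|\le K$.

Suppose $\xi_n\to+\infty$ along a subsequence. Then $|\psi_n(\xi_n)|\ge1$ for large $n$, and the functions $\psi_n(\xi_n+\cdot)/|\psi_n(\xi_n)|$ are bounded by $e^{\kappa\xi+|\xi|/n}$. By the equation they are bounded in $H^2_{\rm loc}$. Any limit satisfies
$$\psi''=B\psi,\qquad|\psi(0)|=1,\qquad|\psi(\xi)|\le e^{\kappa\xi}\ \text{ on }\mathbb R .$$
In an eigenbasis of $B$, each component of $\psi$ is affine or is a combination of $e^{\pm\lambda\xi}$ with $\lambda>\kappa$. The bound forces $\psi\equiv0$, a contradiction.

Hence $(\xi_n)$ is bounded. The $\psi_n$ are again bounded in $H^2_{\rm loc}$. A subsequence of $v_n$ thus converges locally uniformly to a nonzero bounded solution $\phi$ of (2.1) with $c=2$ and $|\phi|\le e^{-\theta\xi}$. By (H$_{\rm crit}$) and Lemma 7.1, $\phi$ is a pulled front, with some amplitude $a\ne0$. By dominated convergence and the same lemma, $\int s_n\to|a|^2/2>0$. This is again a contradiction. ∎

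### 3.4 Bounds when the energy is nonnegative

From now on $b(t)$ is the interface position of $v(\cdot,t)$. By (3.1),
$$b(t)\le b(t')+C\qquad\text{for }t-1\le t'\le t. \tag{3.5}$$
If Theorem A does not apply, then $\mathcal E_c\ge0$ for every $c>2$. Letting $c\to2$ gives
$$E(t)\ge0\qquad\text{for all }t>0. \tag{3.6}$$

**Lemma 3.2 (upper bounds).** *Under* (3.6), *the function $b$ is bounded above. Moreover, for $t\ge2$ and $0\le z\le\frac12$,*
$$|w|+|w'|\lesssim t\,e^{z^2t-z\xi}.$$

*Proof.* Apply Lemma 3.1 with $f=q=0$. Then $Z=-w_t$ and $\int g\cdot w'=-\langle w_t,w'\rangle$, so that
$$e^{2b}\lesssim\|w_t\|^2+\|w_t\|\|w'\| .$$
By (3.3), $\|w'\|^2\le2E+Ce^{2b}$. Hence $e^{2b}\lesssim\|w_t\|^2+E(1)$ for $t\ge1$. Since $\int_1^\infty\|w_t\|^2\le E(1)$, integrating over $[t-1,t]$ and using (3.5) bounds $b$ from above.

Then $e^{z\xi}|g|\lesssim1$ by (3.3), and the last estimate follows from Duhamel's formula for (3.2). ∎

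## 4. Subexponential decay implies polynomial decay

Throughout this section (3.6) is assumed, and all estimates are meant for large $t$.

### 4.1 Definitions and statement

Let $\eta>0$ be small. Let $F$ be a smooth even function such that
$$0\le F''\le\tfrac14,\qquad F(y)=y^2/8\ \text{ for }|y|\le\eta,\qquad F''(y)=0\ \text{ for }|y|\ge2\eta .$$
Put
$$f(\xi,t)=tF(\xi/t),\qquad U=-f_t-f'^2 .$$
With $y=\xi/t$ we have $U=yF'-F-F'^2$ and $dU/dy=F''(y-2F')$. It follows that
$$0\le f\le\min\Big(\frac{\xi^2}{8t},\frac{\eta|\xi|}2\Big),\quad |f'|\le\min\Big(\frac{|\xi|}{4t},\frac\eta2\Big),\quad f'^2\le U\le\eta^2,\quad |U'|\le\frac{2\sqrt U}t. \tag{4.1}$$
Moreover $U=\xi^2/16t^2$ for $|\xi|\le\eta t$.

Let $\psi,G,s,I$ be as in Section 3.3, for this $f$ and for $v(\cdot,t)$. Define
$$M=\|\psi\|^2,\qquad Q=\int\big(|\psi'|^2+U|\psi|^2\big),\qquad S=\int s,$$
$$J=\tfrac12Q+\tfrac12\langle B\psi,\psi\rangle+\int e^{2\xi+2f}R(v),\qquad \Gamma=-\psi''+U\psi+B\psi+G .$$
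Thus $\Gamma$ is the $L^2$-gradient of $J$. By (3.3) and Lemma 3.2,
$$Q+\langle B\psi,\psi\rangle\le2J+CI,\qquad|S|\lesssim I\lesssim1. \tag{4.2}$$

Apply Lemma 3.2 with $z=\min(\xi/2t,\frac12)$ for $\xi>0$, and use $|w|+|w'|\lesssim e^\xi$ for $\xi<0$. This gives, for some $\gamma=\gamma(\eta)>0$,
$$M\lesssim t^{5/2},\qquad\int_{|\xi|\ge\eta t}\big(|\psi|^2+|\psi'|^2\big)\le e^{-3\gamma t}. \tag{4.3}$$
The constants implicit in (4.2) and in Lemmas 4.2 and 4.3 do not depend on $\eta$. The value of $\eta$ is fixed in Lemma 4.4.

For a function $\varphi(\xi,t)$, write
$$[\![\varphi]\!]_T=\Big(\frac1T\int_T^{2T}\|\varphi(\cdot,t)\|^2dt\Big)^{1/2}.$$

**Proposition 4.1 (subexponential decay implies polynomial decay).** *Assume* (3.6) *and*
$$\limsup_{t\to\infty}t^{-1}\ln M(t)\ge0. \tag{4.4}$$
*Then, for large $T$, we have $[\![w]\!]_T\ge T^{-C}$ and*
$$[\![w']\!]_T+[\![w-Pw]\!]_T\lesssim T^{-1/2}[\![w]\!]_T,\qquad \Big(\frac1T\int_T^{2T}e^{2b}dt\Big)^{1/2}\lesssim T^{-3/4}[\![w]\!]_T .$$

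### 4.2 Time derivatives and control of the interface

**Lemma 4.2 (time derivatives).** *The following identities hold:*
$$M'=-4J-2S, \tag{4.5}$$
$$(tJ)'=-t\|\Gamma\|^2-2tf'(b)S+O\big(I+\langle B\psi,\psi\rangle+e^{-2\gamma t}\big). \tag{4.6}$$

*Proof.* System (3.2) reads $\psi_t+\mathcal A\psi=-\Gamma$, where $\mathcal A=2f'\partial_\xi+f''$ is antisymmetric. Since $\langle\Gamma,\psi\rangle=2J+S$, this gives (4.5).

Next,
$$J'=\langle\Gamma,\psi_t\rangle+\int\big(\tfrac12U_t|\psi|^2-f_ts\big).$$
Integrating by parts and using (3.4),
$$\langle\Gamma,\mathcal A\psi\rangle=\int\Big(2f''|\psi'|^2-\big(\tfrac12f''''+f'U'\big)|\psi|^2+\big(2f'+2f'^2+f''\big)s\Big).$$
On $|\xi|\le\eta t$,
$$2f''=\frac1{2t},\qquad f''''=0,\qquad f'U'+\tfrac12U_t=-\frac U{2t},\qquad f_t+2f'^2=0 .$$
Elsewhere all coefficients are bounded and (4.3) applies. Therefore
$$(tJ)'=-t\|\Gamma\|^2+\Big(J-\frac Q2\Big)-t\int(2f'+f'')s+O(e^{-2\gamma t}).$$
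Since $0\le tf''\le\frac14$, (4.6) follows from (3.3). ∎

**Lemma 4.3 (control of the interface).** *For $|\delta|$ small enough, $Z=\Gamma-\delta\psi$ satisfies*
$$S\ge c_0I-C_0\|Z\|^2,\qquad\langle B\psi,\psi\rangle\lesssim\|Z\|^2+I,\qquad I\lesssim\|Z\|^2+\sqrt Q\Big(\|Z\|+\frac{\sqrt M}t\Big).$$

*Proof.* The first inequality is Lemma 3.1 with $q=U-\delta$. The second follows by pairing $Z$ with $\psi-P\psi$, since $\delta\le\beta/2$ and $\|G\|^2\lesssim I$. The third follows from Lemma 3.1, from (4.1), and from the identity
$$\int G\cdot\psi'=\langle Z,\psi'\rangle+\tfrac12\int U'|\psi|^2 .\qquad∎$$

**Lemma 4.4 (almost nonnegative energy, initial time).** *If $\eta$ is small enough, then $tJ\ge-e^{-\gamma t}$ for large $t$. If moreover* (4.4) *holds, then for every small $\varepsilon_1>0$ there are arbitrarily large times $t_1$ with*
$$2J(t_1)\le\varepsilon_1M(t_1),\qquad M(t_1)\ge e^{-\varepsilon_1t_1}.$$

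*Proof.* By (4.6) and Lemma 4.3 with $\delta=0$,
$$(tJ)'\le-(t-C)\|\Gamma\|^2+C(\eta t+1)I+Ce^{-2\gamma t}. \tag{4.7}$$
Also $\int f''|\psi|^2=-2\int f'\psi\cdot\psi'\le Q$, so that $M\le4tQ+e^{-3\gamma t}$.

Consider a time where $J\le0$. Then $Q+|J|\lesssim I$ by (4.2), and Lemma 4.3 yields $I\lesssim\|\Gamma\|^2+e^{-3\gamma t}$. For small $\eta$, (4.7) then gives
$$(tJ)'\le-c_1|tJ|+Ce^{-2\gamma t}$$
for some $c_1>0$. If $tJ<-e^{-\gamma t}$ held at a large time, $tJ$ would therefore tend to $-\infty$ exponentially fast. This contradicts $J\ge-CI\ge-C$, and proves the first claim.

Now let $Y=M+4C_0J$. For small $\eta$, the first claim, (4.5), (4.7) and the lower bound on $S$ give
$$Y'\le-4J+Ce^{-\gamma t}.$$
Let $\varepsilon'=\varepsilon_1/2<\gamma$. By (4.4), $e^{\varepsilon't}Y$ is unbounded above. So there are arbitrarily large times with $Y\ge e^{-\varepsilon't}$ and $Y'\ge-\varepsilon'Y$. At such times $4J\le2\varepsilon'Y$. Hence $Y\le2M$ and $2J\le2\varepsilon'M$, which proves the second claim. ∎

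### 4.3 The frequency function

Define the *frequency* $\nu$ and the *decay exponent* $h$ by
$$\nu=\frac{2tJ}M,\qquad h=3\ln t-\tfrac12\ln M .$$
By (4.3), $h\ge\ln t$. Take $\delta=\nu/t$ in the definition of $Z$, and let
$$\zeta=\frac{t\|Z\|}{\sqrt M},\qquad\rho=\frac{tI}M,\qquad\bar\nu=\nu+2,\qquad H=(h^2+\bar\nu)^{1/2},$$
$$L=\frac h2+\frac{h^2}{4t}-\nu,\qquad \omega(A)=A^2\frac{\bar\nu}t+A\sqrt{\frac{\bar\nu}t}.$$
Fix a small $\varepsilon\in(0,\gamma/4)$, and call a large time *admissible* if $\nu\le\varepsilon t$ and $h\le\varepsilon t$. At such times $M\ge e^{-2\varepsilon t}$, so $\nu\ge-1$ by Lemma 4.4.

**Lemma 4.5 (differential inequalities).** *At admissible times, for every $\alpha\in[0,1]$,*
$$\rho\lesssim\frac{\zeta^2}t+(\zeta+1)\sqrt{\frac{\bar\nu}t}, \tag{4.8}$$
$$t(\nu-\alpha h)'\le-\tfrac12\zeta^2-\alpha\nu+C\omega(L_++1), \tag{4.9}$$
$$tH'\le\nu+C+Ch\bar\nu/t. \tag{4.10}$$
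*The constants do not depend on $\varepsilon$.*

*Proof.* Inserting $Q\le\delta M+CI$ in the last inequality of Lemma 4.3 gives (4.8). By (4.5),
$$th'=3+\nu+O(\rho). \tag{4.11}$$
Since $\langle Z,\psi\rangle=S$, we have $\|\Gamma\|^2=\|Z\|^2+2\delta S+\delta^2M$. Lemmas 4.2 and 4.3 then give
$$\tfrac12M\nu'=-t\|Z\|^2+\ell S+O\big(I+\|Z\|^2+e^{-2\gamma t}\big),\qquad\ell=-\nu-2tf'(b).$$

If $\ell\le0$, then $|\ell|\le\varepsilon t+C$, because $b$ is bounded above. Lemma 4.3 gives $\ell S\le C_0|\ell|\|Z\|^2$, which is absorbed by the first term. If $\ell>0$, then $\ell S\lesssim\ell I$.

To bound $\ell$, distinguish three cases.

- If $\rho<t^{-2}$, then $\ell_+\rho\lesssim1/t$, because $\ell\le1+\eta t$.
- If $b\ge0$, then $\ell\le-\nu\le L$.
- If $\rho\ge t^{-2}$ and $b<0$, then $|b|-f(b)=-\frac12\ln I\le h$. By (4.1), first $|b|\le2h$ and then $|b|\le h+h^2/2t$. Hence $\ell\le|b|/2-\nu\le L$.

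In all cases,
$$t\nu'\le-\zeta^2+C(L_++1)\rho+C/t. \tag{4.12}$$

For $1\le A\le\varepsilon t$ and small $\varepsilon$, (4.8) and Young's inequality give
$$CA\rho\le\tfrac12\zeta^2+C'\omega(A).$$
Note that $L_++1\le h\le\varepsilon t$ and $1/t\le\omega(1)$. Taking $A=L_++1$, we get (4.9) from (4.11) and (4.12). Taking $A=h$, we get
$$t(H^2)'\le2h(\nu+3)+C\omega(h).$$
Dividing by $2H\ge2h$ gives (4.10). ∎

**Lemma 4.6 (bounded frequency).** *Under* (4.4), *all large times are admissible, $\nu$ is bounded, $h=O(\ln t)$, and $\int^\infty\zeta^2\,dt/t<\infty$.*

*Proof.* Let $\varepsilon_1=\varepsilon/10$. Lemma 4.4 provides a large time $t_1$ with $\nu(t_1)\le\varepsilon_1t_1$ and $h(t_1)\le\varepsilon_1t_1$.

*Step 1: $h$ and $\nu$ are $O(t^{2/3})$.* At an admissible time where $\nu\ge\frac35h$, we have $L\le0$. Then (4.9) gives $t(\nu-\frac35h)'\le-\frac35\nu+C<0$. So, as long as times remain admissible,
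$$\nu\le\tfrac35h+\varepsilon_1t_1. \tag{4.13}$$
By (4.10) and the smallness of $\varepsilon$, it follows that $tH'\le\frac23H+2\varepsilon_1t_1$. Since $H(t_1)\le2\varepsilon_1t_1$,
$$h\le H\le5\varepsilon_1t_1(t/t_1)^{2/3}.$$
With (4.13), this shows that every $t\ge t_1$ is admissible, and it proves the claim.

*Step 2: $\liminf h/\sqrt t=0$.* Otherwise $h\ge12\sigma\sqrt t$ for all large $t$, where $\sigma>0$ can be taken as small as desired. Let $\Lambda=h/2-\nu$. By Step 1, $L=\Lambda+O(t^{1/3})$.

At a large time where $\Lambda\le\sigma\sqrt t$, we have
$$\nu\ge5\sigma\sqrt t,\qquad L_++1\le2\sigma\sqrt t,\qquad\omega(L_++1)\le6\sigma\bar\nu .$$
For small $\sigma$, (4.9) with $\alpha=\frac12$ then gives $t\Lambda'\ge\nu/4\ge\sigma\sqrt t$. Therefore
$$t(\Lambda-\sigma\sqrt t)'\ge\tfrac12\sigma\sqrt t$$
at such times. Hence $\Lambda\ge\sigma\sqrt t$ for all large $t$.

Now (4.10) and Step 1 give $tH'\le H/2-\sigma\sqrt t+O(t^{1/3})$. So $t(H/\sqrt t)'\le-\sigma/2$ eventually. This is impossible, since $H>0$.

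*Step 3: conclusion.* Fix $\sigma_0>0$ so small that, by (4.9) with $\alpha=0$,
$$t\bar\nu'\le\bar\nu/4\qquad\text{whenever }h\le\sigma_0\sqrt t .$$
Also $tH'\le C\bar\nu$ by (4.10).

Let $\sigma\ll\sigma_0$. By Step 2 and (4.13), there is a large time $t_2$ at which $\bar\nu$ and $H$ are at most $\sigma\sqrt{t_2}$. As long as $h\le\sigma_0\sqrt t$, the two inequalities above give
$$\bar\nu+H\le C\sigma\sqrt{t_2}\,(t/t_2)^{1/4}.$$
This bound therefore holds for all $t\ge t_2$.

Consequently $\omega(h)\lesssim t^{-1/4}\bar\nu$, and (4.9) becomes
$$t\bar\nu'+\tfrac12\zeta^2\le Ct^{-1/4}\bar\nu .$$
Thus $\nu$ is bounded and $\zeta^2/t$ is integrable. Finally $tH'\le C$, so $h=O(\ln t)$. ∎

### 4.4 End of the proof of Proposition 4.1

By (4.8) and Lemma 4.6,
$$\int_T^{2T}\rho\,\frac{dt}t\lesssim T^{-1/2}.$$
Since $tM'/M=-2\nu+O(\rho)$, it follows that $M(t)\asymp M(T)$ on $[T,2T]$. With (4.2) we obtain
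$$\frac1T\int_T^{2T}I\,dt\lesssim T^{-3/2}M(T),\qquad\frac1T\int_T^{2T}\big(Q+\langle B\psi,\psi\rangle\big)dt\lesssim T^{-1}M(T).$$

For fixed $A$ and large $t$, we have $U\ge A^2/16t$ on $|\xi|\ge A\sqrt t$. If $A$ is large, the second estimate shows that this region carries at most half of $\int_T^{2T}M\,dt$. On its complement, $|\psi|\le e^{A^2/8}|w|$. Hence $M(T)\lesssim[\![w]\!]_T^2$.

The proposition now follows from $M\ge t^{-C}$ and from
$$e^{2b}\le I,\qquad\|w'\|^2\le2Q,\qquad\beta\|w-Pw\|^2\le\langle B\psi,\psi\rangle .\qquad∎$$

## 5. Polynomial decay implies convergence

Assume (3.6) and (4.4). This section proves the conclusion of item 2 of Theorem 1.

### 5.1 Asymptotics of the leading edge

Let $p_t$ be the heat kernel, and let $\mathbf 1_+$ be the indicator function of $(0,\infty)$.

**Lemma 5.1 (leading edge).** *There are an integer $k\ge0$ and a vector $a_k\in\ker B\setminus\{0\}$ such that*
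$$[\![w]\!]_T\asymp T^{-k-3/4},\qquad[\![\,w-\mathbf 1_+a_k\partial^{2k+1}p_t\,]\!]_T\lesssim T^{-k-5/4+1/16}.$$

*Proof.* Suppose that $[\![w]\!]_T\lesssim T^{-m}$ for some real $m$. By (4.3), this holds for $m=-3/2$. Let $\sigma<m+3/4$ be a noninteger, and let $n$ be the least nonnegative integer with $n+1>\sigma$. We claim that there are $a_j\in\ker B$ such that
$$\Big[\!\!\Big[w-\mathbf 1_+\sum_{j<n}a_j\partial^{2j+1}p_t\Big]\!\!\Big]_T\lesssim T^{1/4-\sigma}. \tag{5.1}$$

*Reduction to an odd function.* Let $W(\xi,t)=Pw(\xi,t)-Pw(-\xi,t)$. For $l>1$, the bound $|w|\le Ke^\xi$ gives
$$\|w\|_{L^2(\mathbb R_-)}\lesssim l\|w'\|+\sqrt l\,e^{-l}.$$
Take for $l$ a large multiple of $\ln T$. Proposition 4.1 then gives
$$[\![w-\mathbf 1_+W]\!]_T\lesssim T^{-m-1/2}\ln T\lesssim T^{1/4-\sigma}.$$
It remains to expand $W$.

*The source term.* We have $W_t=W''+\tilde g$, where $\tilde g(\xi)=Pg(-\xi)-Pg(\xi)$ is odd. Let $\epsilon>0$ and $\alpha(t)=e^{(1-\epsilon)b(t)}$. Since $b$ is bounded above, (3.3) shows that $\|\tilde g\|$ and each absolute moment of $\tilde g$ are $O(\alpha)$. For small $\epsilon$, Proposition 4.1 and Hölder's inequality give
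$$\frac1T\int_T^{2T}\alpha^2dt\lesssim T^{-2\sigma}.$$
Let $t\in[T,2T]$. Write Duhamel's formula from time $1$, and split the integral at $t'=T/2$.

*Late times.* Let $\hat g(z,t')$ be the Fourier transform of $\tilde g(\cdot,t')$. By oddness, $|\hat g|\lesssim|z|\alpha$. Hence
$$\|p_{t-t'}*\tilde g(t')\|\lesssim(1+t-t')^{-3/4}\alpha(t').$$
By Young's inequality in time, the part $t'\ge T/2$ contributes $O(T^{1/4-\sigma})$ to $[\![\cdot]\!]_T$.

*Early times.* For $1\le t'\le T/2$, Taylor's formula gives
$$e^{z^2t'}\hat g(z,t')=\sum_{j<n}\gamma_j(t')z^{2j+1}+O\big(t'^n\alpha(t')|z|^{2n+1}e^{z^2t'}\big),\qquad|\gamma_j(t')|\lesssim t'^j\alpha(t').$$
Multiply by $e^{-z^2t}$ and integrate in $t'$. The remainder has $L^2$ norm at most
$$CT^{-n-3/4}\int_1^{T/2}t'^n\alpha\,dt'\lesssim T^{1/4-\sigma}.$$
For $j<n$ we have $j+1<\sigma$, so $\gamma_j$ is integrable. Extending its integral to infinity costs $T^{-j-3/4}T^{j+1-\sigma}=T^{1/4-\sigma}$. The term coming from $W(\cdot,1)$ is expanded in the same way. This proves (5.1).

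*Iteration.* Choose $\sigma>m+1/2$. If all the $a_j$ in (5.1) vanish, then $m$ can be increased by $1/4$. Since $[\![w]\!]_T\ge T^{-C}$, this can happen only finitely many times. So eventually there is a first nonzero coefficient $a_k$. As $\|\mathbf 1_+\partial^{2j+1}p_t\|\asymp t^{-j-3/4}$, we get $[\![w]\!]_T\asymp T^{-k-3/4}$.

Finally, apply (5.1) with $m=k+\frac34$ and $\sigma=k+\frac32-\frac1{16}$. The size of $w$ forces $a_j=0$ for $j<k$ and $a_k\ne0$. ∎

### 5.2 Renormalized energy

Let $\tau=k+\frac32$, and pass to the frame of the interface:
$$\tilde v(y,t)=u(2t-\tau\ln t+y,t),\qquad\tilde w=e^y\tilde v,\qquad\tilde G=e^yN(\tilde v).$$
The interface position of $\tilde v$ is $\tilde b=b+\tau\ln t$, and
$$\tilde w_t=\tilde w''-B\tilde w-\tilde G+\frac\tau t(\tilde w-\tilde w').$$

Let
$$\Omega=t^\tau a_k\partial^{2k+1}p_t=\sqrt t\,\Psi(y/\sqrt t)\,a ,$$
where $\Psi$ is an odd Schwartz function with $\Psi'(0)=1$. The vector $a=a_k\partial^{2k+2}p_1(0)$ is nonzero. We have
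$$\Omega_t=\Omega''+\frac\tau t\Omega,\qquad\Omega'(0,t)=a,\qquad|\Omega_t|\lesssim\frac{|y|^3}{t^2},\qquad|\Omega'|\lesssim1,\qquad\|\Omega''\|\lesssim t^{-1/4}.$$

Let $r=\tilde w-\mathbf 1_+\Omega$. Translating $\mathbf 1_+\Omega$ by $\tau\ln t$ changes it by $O(t^{1/4}\ln t)$ in $L^2$. Hence Lemma 5.1 and Proposition 4.1 give
$$[\![r]\!]_T\lesssim T^{1/3},\qquad[\![\tilde w']\!]_T\lesssim T^{1/4},\qquad\frac1T\int_T^{2T}e^{2\tilde b}dt\lesssim1. \tag{5.2}$$

With $\delta_0$ the Dirac mass at the origin, define
$$\Theta=\tilde w''-B\tilde w-\tilde G-\mathbf 1_+\Omega''=r''+a\delta_0-Br-\tilde G .$$
Then $\Theta\in L^2$ and $r_t=\Theta+\frac\tau t(r-\tilde w')$. The *renormalized energy* is
$$\mathcal F(t)=\int\Big(\tfrac12|r'|^2+\tfrac12Br\cdot r+e^{2y}R(\tilde v)\Big)dy-a\cdot r(0,t).$$

**Lemma 5.2 (relaxation).** *The function $\|\Theta\|^2$ is integrable near $t=+\infty$. The functions $\tilde b$ and $\|r'\|$ are bounded above.*

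*Proof.* Differentiating,
$$\mathcal F'=-\langle\Theta,r_t\rangle+\int_0^\infty\tilde G\cdot\Omega_t\,dy\le-\tfrac12\|\Theta\|^2+\frac C{t^2}\Big(\|r\|^2+\|\tilde w'\|^2+1+e^{2\tilde b}\Big).$$
By (5.2), the last term is integrable in time. So $\mathcal F$ is bounded above.

Since $|r(0,t)|\le K$, (3.3) gives
$$\tfrac12\|r'\|^2\le\mathcal F+C(1+e^{2\tilde b}). \tag{5.3}$$
By (5.2), $\tilde b$ is bounded above along a sequence of times tending to infinity. So $\mathcal F$ is bounded below along this sequence, and $\|\Theta\|^2$ is integrable.

Now apply Lemma 3.1 to $\tilde v$ with $f=q=0$. Here $Z=-\Theta-\mathbf 1_+\Omega''$, so
$$c_0e^{2\tilde b}\le\int\tilde G\cdot r'+\int_0^\infty\tilde G\cdot\Omega'+C(\|\Theta\|^2+1).$$
The second integral is $O(e^{\tilde b})$. Away from $y=0$ we have $\tilde G=r''-Br-\Theta$. The first integral therefore equals
$$-\langle\Theta,r'\rangle+\tfrac12\big(|r'(0^-)|^2-|r'(0^+)|^2\big),$$
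which is at most $\|\Theta\|\|r'\|+C$.

With (5.3) this yields $e^{2\tilde b}\lesssim1+\|\Theta\|^2$. Integrating over $[t-1,t]$ and using (3.5) bounds $\tilde b$ above. Then (5.3) bounds $\|r'\|$. ∎

### 5.3 Convergence

Let $t_n\to\infty$. By parabolic estimates, a subsequence of $\tilde v(\cdot,t_n+\cdot)$ converges locally uniformly, together with two space derivatives. We have
$$\tilde v''+2\tilde v'-\nabla V(\tilde v)=e^{-y}(\Theta+\mathbf 1_+\Omega'').$$
By Lemma 5.2, the limit solves (2.1) with $c=2$ at every time. Let $\phi$ be the limit of $\tilde v(\cdot,t_n)$.

Since $\tilde b$ is bounded above, $|\tilde v|\lesssim e^{-\theta y}$. So $\phi$ satisfies the same bound, and the convergence is uniform on each $[-L,\infty)$. Since $\|r'\|$ is bounded and $\Omega'\to a$ locally uniformly, $(e^y\phi)'-a$ belongs to $L^2(\mathbb R_+)$. By Lemma 7.1, $\phi\in\Phi(a)$.

This is the conclusion of item 2 of Theorem 1. Undoing the rescaling of Section 3.2 adds a constant to $X(t)$, and this constant is absorbed by changing $a$.

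## 6. Proofs of Theorems 1 and 2 and of Proposition 2

### 6.1 Proof of Theorem 1

There are three cases.

(a) Theorem A applies. Then $c_{\rm inv}>2$.

(b) Both (3.6) and (4.4) hold. Then the conclusion of item 2 holds by Section 5, and in particular $c_{\rm inv}=2$.

(c) Inequality (3.6) holds and (4.4) fails. Then $\|w\|$ decays exponentially. Since $|w'|\lesssim t$, so does $\sup|w|$. As $e^{\theta b}=\sup|v|^\kappa|w|^\theta$, there is $\gamma_1>0$ such that
$$b(t)\le-\gamma_1t\qquad\text{for large }t. \tag{6.1}$$
Hence $c_{\rm inv}<2$.

The value of $c_{\rm inv}$ thus determines the case, which proves items 1 and 2.

In cases (a) and (b), the limit points of $u(X(t)+\cdot,t)$ form a compact connected set for locally uniform convergence. Under (H$_{\rm count}$) this set is at most countable, hence a single point. ∎

### 6.2 Proof of Proposition 2

For $\lambda>0$, let
$$A_\lambda(t)=e^{-(\lambda^2+1)t}\int e^{\lambda x}Pu\,dx,\qquad D_\lambda(t)=\int e^{\lambda x}|u|^2dx .$$
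Then
$$A_\lambda'=-e^{-(\lambda^2+1)t}\int e^{\lambda x}PN(u)\,dx,\qquad\text{so}\qquad|A_\lambda'|\lesssim e^{-(\lambda^2+1)t}D_\lambda .$$
The inequality $\int e^{\lambda x}|u_x|^2\ge\frac{\lambda^2}4D_\lambda$ gives
$$D_\lambda'\le\Big(\frac{\lambda^2}2+2\Big)D_\lambda+C\int e^{\lambda x}|u|^3dx. \tag{6.2}$$

In particular $D_\lambda(t)\le e^{(\lambda^2/2+C)t}D_\lambda(0)$, with $C$ locally uniform in $u_0$. So, for large $\lambda$, the limit $A_\lambda(\infty)$ exists, depends continuously on $u_0$, and satisfies
$$|A_\lambda(\infty)-A_\lambda(0)|\lesssim\lambda^{-2}\int e^{\lambda x}|u_0|\,dx .$$
Under (2.2), $|A_\lambda(0)|\gtrsim\int e^{\lambda x}|u_0|$ for large $\lambda$. Hence $A_\lambda(\infty)\ne0$ for some large $\lambda$, and this remains true for nearby initial conditions.

On the other hand, suppose $c_{\rm inv}<2$, so that (6.1) holds.

- For $0<\lambda<2\theta$, we have $D_\lambda\lesssim e^{\lambda(2t+b)}\lesssim e^{\lambda(2-\gamma_1)t}$.
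- For $\lambda>\sqrt2$, the last term of (6.2) is at most $o(1)D_\lambda+Ce^{2\lambda t}$, because $u\to0$ uniformly on $x\ge2t$. The growth rate of $D_\lambda$ is thus at most $\max(\lambda^2/2+2,\,2\lambda)$.

These two ranges cover $(0,\infty)$, and in each of them the growth rate is less than $\lambda^2+1$, locally uniformly. Therefore $A_\lambda(\infty)$ is defined and holomorphic in a complex neighbourhood of $(0,\infty)$.

For $0<\lambda<\theta$ we have $\int e^{\lambda x}|u|\lesssim e^{\lambda(2t+b)}$, so $A_\lambda(\infty)=0$. By analyticity, $A_\lambda(\infty)=0$ for all $\lambda>0$. The same is trivially true if $u$ vanishes identically at some time.

Thus $c_{\rm inv}\ge2$ near every $u_0$ satisfying (2.2). Such initial conditions are dense: cut off $u_0$ far to the right, and add further to the right a small positive bump in a direction of $\ker B$. ∎

### 6.3 Proof of Theorem 2

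Suppose $e_+$ is unstable. By Theorem 1 and (G\*), $u(X_+(t)+\cdot,t)\to\phi_+$ uniformly on each $[-L,\infty)$, and $\phi_+(-\infty)=m_+\in\mathcal M$. Choose a $C^1$ function $L(t)\to\infty$, with $L'\to0$, growing so slowly that the convergence is uniform on $[-2L(t),\infty)$. Then $x_+=X_+-L$ satisfies the assumption of Theorem B.

Suppose instead $e_+\in\mathcal M$. Let $m_+=e_+$ and $x_+(t)=Ct$ with $C$ large. Estimate (3.1), which holds at any critical point, shows that $u\to m_+$ uniformly on $x\ge x_+(t)/2$.

Define $x_-$ symmetrically, and apply Theorem B. On $[x_-,x_+]$ the two brackets in Theorem 2 tend to zero uniformly, and so does $u-\mathcal P$. On $[x_+,\infty)$, the pattern $\mathcal P$ tends uniformly to $m_+$ and the left bracket tends to zero. The required convergence there is then the one just established. The left half-line is treated in the same way. ∎

## 7. Some properties of the profiles of travelling fronts

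### 7.1 Asymptotics at the linear speed

The normalization of Section 3.2 is used here.

**Lemma 7.1 (amplitude of a front).** *Let $\phi$ be a bounded solution of* (2.1) *with $c=2$ and $|\phi|\lesssim e^{-\theta\xi}$, and let $w=e^\xi\phi$. There is $a\in\ker B$ such that $w=a\xi+O(1)$ and $w'\to a$ at $+\infty$, and*
$$\int e^{2\xi}\big(\phi\cdot N(\phi)-2R(\phi)\big)d\xi=\tfrac12|a|^2 .$$

*Proof.* We have $w''=Bw+g$ with $|g|\lesssim e^{-|\xi|/2}$. Two integrations give the asymptotics of $Pw$.

In an eigendirection of $B$ with positive eigenvalue, the bound $|w|\lesssim e^{\kappa\xi}$ excludes the growing exponential. By variation of constants, that component and its derivative tend to zero at $+\infty$.

Since $(e^{2\xi}\phi')'=O(e^{2\xi})$ and $\phi$ is bounded, $\phi'$ is bounded. So $w$ and $w'$ tend to zero at $-\infty$. Multiplying the equation by $w'$ gives $\int g\cdot w'=\frac12|a|^2$, and (3.4) concludes. ∎

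For a critical front, $a=0$. Multiplying the equation by $w$ and using the lemma then gives
$$\int\Big(\tfrac12|w'|^2+e^{2\xi}\big(V(\phi)+\tfrac12|\phi|^2\big)\Big)d\xi=0 .$$
If $V(u)\ge-\frac12|u|^2$ for all $u$, this forces $w\equiv0$. So (H$_{\rm crit}$) holds for such potentials.

### 7.2 Proof of Proposition 1

By [JR], only (G\*) has to be considered. The coercive Morse potentials whose least Hessian eigenvalue is simple at each critical point form an open dense set. It suffices to work in a small neighbourhood of one of them, where the finitely many critical points depend continuously on $V$.

*Invariant manifolds.* Along a front, $\frac12|\phi'|^2-V(\phi)$ is bounded and strictly decreasing. Hence $(\phi,\phi')$ tends at $-\infty$ to some $(e_-,0)$, where $e_-$ is a critical point, and $V(\phi)>V(e_-)$ everywhere. If $j$ is the Morse index of $e_-$, the unstable manifold of $(e_-,0)$ has dimension $d-j$.

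At the invaded point $e$, the front lies in a local manifold $\mathcal S$ that depends on its type.

- *Pushed:* the strong stable manifold of the eigenvalues less than $-c/2$. Its dimension is $d$, and $c$ is an additional unknown.
- *Pulled:* the strong stable manifold, at $c=c_{\rm lin}$, of the eigenvalues at most $-c/2$. Its dimension is $d+1$.
- *Critical:* the hypersurface $\{a=0\}$ of the previous manifold. Its dimension is $d$.

The unstable manifold and the first two of these manifolds are $C^2$, and depend continuously on $V$ in the $C^1$ sense [HPS]. In the normalization of Lemma 7.1, $a=Pw'(0)+\int_0^\infty Pg$. This is a $C^1$ function on the second manifold, with nonzero differential at the equilibrium, and it depends on $V$ in the same way. So the third manifold is $C^1$.

*The connection equation.* Let $\mathcal T_n$ be the time-$n$ map of (2.1) in $\mathbb R^{2d}$. For large $n$, each front gives a solution of
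$$\mathcal T_n(z_-)-z_+=0, \tag{7.1}$$
with $z_-$ in the local unstable manifold and $z_+$ in $\mathcal S$. The number of unknowns minus the number of equations is $1-j$ for pushed and pulled fronts, and $-j$ for critical fronts.

Translating the front gives a curve of solutions of (7.1). If all solutions are regular, this difference must therefore be at least $1$. Then there is no critical front, $j=0$ for the other fronts, and the solutions are locally just translates of one another. This gives (G\*).

Restrict $z_\pm$ to closed discs, the orbit segment to a closed ball and, in the pushed case, $c-c_{\rm lin}$ to a compact subset of $(0,\infty)$. Countably many such compact pieces cover all fronts. On each piece, regularity of all solutions is an open condition on $V$. It remains to show that this condition is dense.

*Density.* Let $\phi$ be a front in such a piece. On the unstable manifold near $e_-$, we have
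$$\phi'=\Lambda(\phi-e_-)+o(|\phi-e_-|),\qquad\phi''=\Lambda^2(\phi-e_-)+o(|\phi-e_-|),$$
where $\Lambda$ is positive definite on the unstable directions. Thus $|\phi-e_-|$ is increasing and $\phi''\ne0$ near $\xi=-\infty$. Since $\phi$ never returns to $e_-$, it has an arc that is visited only once and on which $\phi'$ and $\phi''$ do not vanish.

Perturb $V$ by smooth functions $W$ supported near this arc. Regularity does not depend on the size of the local manifolds, so these may be shrunk to avoid the supports. Suppose that the derivative of (7.1) with respect to $W$ is not onto. Then a nonzero solution $\chi$ of the adjoint system
$$\chi''-c\chi'=D^2V(\phi)\chi$$
satisfies $\int\chi\cdot\nabla W(\phi)\,d\xi=0$ for all such $W$.

Varying the normal derivative of $W$ shows that $\chi=\alpha\phi'$ on the arc, for some scalar function $\alpha$. Varying the values of $W$ shows that $\alpha$ is constant. Comparing with the derivative of (2.1) gives $2c\alpha\phi''=0$. Hence $\chi\equiv0$, a contradiction.

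By compactness, finitely many perturbations $W$ make (7.1) a submersion near all its solutions in the piece. The equation is $C^2$ when the difference of dimensions is $1$, and at least $C^1$ otherwise, so Sard's theorem applies. It provides arbitrarily small perturbations for which all these solutions are regular. ∎
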